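\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=violet,citecolor=violet]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pr}{\mathrm{pr}}

\title[Hom complexes and multiplicativity]{Hom complexes with square-free codomains and the undecidability of multiplicativity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05C15, 05C76, Secondary 55U05, 20F10, 03D35}
\keywords{Hom complex, multiplicative graph, Hedetniemi's conjecture, square-free graph, undecidability}

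\begin{document}
\begin{abstract}
A finite graph $H$ is multiplicative if a product $G\times G'$ can be mapped homomorphically to $H$ only when $G$ or $G'$ can. Hedetniemi's conjecture was the assertion that complete graphs are multiplicative. We prove that no algorithm decides whether a given graph is multiplicative, even for connected, triangle-free, $3$-colorable graphs. More precisely, from a finite connected simplicial complex $K$ and a surjection $\pi_1(K)\to(\Z/p)^2$, with $p\geq5$ prime, we build a graph which is multiplicative exactly when no abelian subgroup of $\pi_1(K)$ maps onto $(\Z/p)^2$. The construction also yields multiplicative graphs which are not strongly multiplicative. The proof applies a fixed point theorem to the contractible components of Hom complexes with square-free codomains.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

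A finite graph $H$ is \emph{multiplicative} if, for all finite graphs $G$ and $G'$,
\[
G\times G'\to H\quad\text{implies}\quad G\to H\ \text{ or }\ G'\to H.
\]
Here $\times$ is the categorical product, and an arrow indicates that a graph homomorphism exists. Hedetniemi \cite{Hed66} conjectured that every complete graph $K_n$ is multiplicative. This is true for $n\leq 3$ \cite{ES85} and false for $n\geq4$; see \cite{Shi19,Tar23} and the survey \cite{Zhu25}. The wider problem of determining which graphs are multiplicative goes back to H\"aggkvist, Hell, Miller and Neumann-Lara \cite{HHMN88}, who showed that cycles are. Later additions to the list include the circular cliques below $K_4$ \cite{Tar05}, the square-free graphs \cite{Wro17}, and the graphs in which every edge lies in at most one square \cite{TW19}.

The last two of these results have topological proofs. The topology of homomorphisms into a square-free graph $B$ is now well understood: Fujii, Kimura and Nozaki \cite{FKN}, and independently Matsushita \cite{Mat25}, determined the homotopy type of every component of the Hom complex $\Hom(G,B)$. We use their result to show that the classification problem for multiplicative graphs has no effective solution. Write $C_n$ for the cycle of length $n$.

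\begin{theorem}\label{thm:main}
Let $p\geq5$ be a prime. There is no algorithm which, given a finite connected graph $H$ with $C_p\to H\to C_{p-2}$, decides whether $H$ is multiplicative. Moreover, the set of finite multiplicative graphs is $\Pi^0_1$-complete.
\end{theorem}

Thus the problem is undecidable for triangle-free $3$-colorable graphs, and even for graphs arbitrarily close to being bipartite. Theorem~\ref{thm:main} comes from an exact criterion for a large family of graphs.

\begin{theorem}\label{thm:criterion}
Let $p\geq5$ be a prime, $K$ a finite connected simplicial complex, and $\theta\colon\pi_1(K)\to(\Z/p)^2$ a surjective homomorphism. From these data one can compute a finite connected graph $H(K,\theta)$ with $C_p\to H(K,\theta)\to C_{p-2}$, for which the following are equivalent.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $H(K,\theta)$ is multiplicative.
\item No abelian subgroup of $\pi_1(K)$ is mapped onto $(\Z/p)^2$ by $\theta$.
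\end{enumerate}
\end{theorem}

For example, if $K$ is a closed orientable surface of positive genus, then $H(K,\theta)$ is multiplicative if and only if the genus is at least two.

The multiplicative graphs obtained in this way are of a new kind. Following Tardif and Wrochna \cite{TW19}, call $H$ \emph{strongly multiplicative} if the following holds: whenever $G$ and $G'$ are connected graphs containing odd cycles $C$ and $C'$ respectively, and the subgraph $(G\times C')\cup(C\times G')$ of $G\times G'$ maps to $H$, one of $G$ and $G'$ maps to $H$. They observed that all graphs then known to be multiplicative are strongly multiplicative, and we know of no later exception.

\begin{theorem}\label{thm:strong}
There is a finite connected multiplicative graph which is not strongly multiplicative.
\end{theorem}

Let us sketch the proof of Theorem~\ref{thm:criterion}. We start from two square-free graphs $B_1$ and $B_2$, neither of which maps to the other. Each is a ring of $p$-cycles, and each has a $p$-fold cover which maps to $C_p$. The graph $H(K,\theta)$ is a bundle over $B_1\times B_2$. Its fiber is made from $K$ in such a way that a closed walk which winds around $B_1$ and $B_2$ is forced to trace a loop in $K$ whose value under $\theta$ records the two winding numbers.

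A homomorphism $G\times G'\to H(K,\theta)$ induces homomorphisms from $G\times G'$ to $B_1$ and to $B_2$. Outside a degenerate case, each of these determines a contractible component of $\Hom(G\times K_2,B_i)$ or of $\Hom(G'\times K_2,B_i)$. The involution of $K_2$ has a fixed point in that component, which provides a homomorphism to $B_i$ from one of the two factors. If the same factor serves for $B_1$ and $B_2$, then it maps to $H(K,\theta)$. If different factors serve, then either one of them maps to $C_p$, or we find a loop in each, and the product of these loops is a torus in $K$ violating (2). Conversely, such a torus gives two graphs which witness the failure of (1). Finally, the existence of the torus can be made to encode the word problem of a group.

\subsection*{Outline of this paper}
Section~\ref{sec:prelim} sets up terminology, and Section~\ref{sec:H} constructs $H(K,\theta)$. The two directions of Theorem~\ref{thm:criterion} are proved in Sections~\ref{sec:non} and~\ref{sec:mult}. Section~\ref{sec:undec} supplies the group theory and completes the proofs of the three theorems above.

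\subsection*{Related work}
The closest earlier work is that of Wrochna \cite{Wro17} and of Tardif and Wrochna \cite{TW19}. The idea that a homomorphism from a product to a square-free graph either winds around a single cycle or can be deformed so as to depend on one factor only is theirs. Proposition~\ref{prop:trichotomy} is the version of it that we need, and we derive it from \cite{FKN} and the Lefschetz fixed point theorem. The commutation of loops coming from different factors (Lemma~\ref{lem:grid}) is used in those papers too, and belongs to Matsushita's theory of $2$-fundamental groups \cite{Mat17}. Our fiber is an exponential graph, a tool used in this subject since \cite{ES85}. What is new here is the twisted bundle over two incomparable bases, and the criterion that it satisfies.

Finitely presented groups have been encoded in graphs to obtain other undecidability results, for instance in \cite{GJKS}. The group in Section~\ref{sec:undec} is an amalgam of the kind familiar from proofs of the Adian--Rabin theorem. Raanes \cite{Raa26} has recently announced counterexamples to the weak Hedetniemi conjecture. We use neither these nor the counterexamples of \cite{Shi19,Tar23}. To our knowledge, the decidability of multiplicativity had not been settled before.

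\subsection*{Remarks on combinatorial applications}
It is remarked in \cite{FKN} that Hom complexes with square-free codomains appear too simple to be of use in coloring problems. In our argument this simplicity is what produces colorings, since contractible complexes have fixed points.

Theorem~\ref{thm:main} rules out any characterization of multiplicative graphs that can be checked by a finite computation. It also implies that the smallest witnesses to non-multiplicativity obey no computable bound, and that the multiplicativity of some graph is unprovable in ZFC (Corollary~\ref{cor:consequences}).

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs}
Graphs are undirected and have no multiple edges. They have no loops, except for \emph{reflexive} graphs, which have a loop at every vertex. They are finite, except for some covering graphs. We write $u\sim v$ for adjacency. A \emph{homomorphism} is a map between vertex sets that preserves $\sim$. The \emph{product} $G\times G'$ has vertex set $V(G)\times V(G')$, with $(u,u')\sim(v,v')$ if and only if $u\sim v$ and $u'\sim v'$. The vertices of $K_2$ are $0$ and $1$, and those of $C_n$ are the elements of $\Z/n$. We write $\pr\colon G\times K_2\to G$ for the projection.

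A product of two connected graphs, each with an edge, is connected as soon as one of them has a closed walk of odd length. If $\ell\geq p$ are odd, then $C_\ell\to C_p$. In a graph of odd girth $p$, every closed walk of length $p$ is a cycle. A graph is \emph{square-free} if it has no subgraph $C_4$. In such a graph, two distinct vertices have at most one common neighbor.

\subsection{Hom complexes}
An element of the poset $\Hom(G,B)$ assigns a nonempty set $\eta(v)\subseteq V(B)$ to each vertex $v$ of $G$, so that every element of $\eta(u)$ is adjacent to every element of $\eta(v)$ whenever $u\sim v$. The order is pointwise inclusion, and the minimal elements are the homomorphisms. Topological terms applied to this poset refer to its order complex. Two homomorphisms below a common element can be transformed into each other by changing the image of one vertex at a time. Hence the same holds for any two homomorphisms in one component.

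\subsection{Walks and voltages}
For a simplicial complex $X$, let $X^\circ$ be the reflexive graph formed by its vertices and edges. A closed walk in $X^\circ$ determines a loop in $X$. Graphs are regarded as $1$-dimensional complexes, so their fundamental groups are free.

Let $\Lambda$ be an abelian group. A \emph{voltage} on a graph $G$ assigns an element $\omega(u,v)\in\Lambda$ to every ordered pair of adjacent vertices, with $\omega(v,u)=-\omega(u,v)$ and with value $0$ on loops; see \cite{GT87}. The voltage $\omega(\gamma)$ of a walk $\gamma$ is the sum over its steps. Two voltages $\omega$ and $\omega'$ agree on all closed walks if and only if
\begin{equation}\label{eqn:coboundary}
\omega'(u,v)=\omega(u,v)+t(v)-t(u)
\end{equation}
for some function $t\colon V(G)\to\Lambda$. For a connected complex $X$, every homomorphism $\pi_1(X)\to\Lambda$ is given by a voltage on $X^\circ$, which can be chosen to vanish on a spanning tree. We use the same letter for both.

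The \emph{derived graph} $G^\omega$ has vertex set $V(G)\times\Lambda$, with $(u,s)\sim(v,s')$ if and only if $u\sim v$ and $s'=s+\omega(u,v)$. It is connected if $G$ is connected and the voltages of closed walks generate $\Lambda$.

\begin{lemma}\label{lem:invariance}
Let $\omega$ be a voltage on a square-free graph $B$, and let $f$ and $f'$ be homomorphisms in the same component of $\Hom(G,B)$. Then $\omega(f\gamma)=\omega(f'\gamma)$ for every closed walk $\gamma$ in $G$.
\end{lemma}
\begin{proof}
We may assume that $f$ and $f'$ differ at exactly one vertex $v$. All neighbors of $v$ are then sent to the unique common neighbor $c$ of $f(v)$ and $f'(v)$. A passage of $\gamma$ through $v$ contributes $\omega(c,f(v))+\omega(f(v),c)=0$ to $\omega(f\gamma)$, and likewise $0$ to $\omega(f'\gamma)$. The other steps have the same images under $f$ and $f'$.
\end{proof}

\subsection{Simplification}\label{subsec:simplification}
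Call a simplicial complex $X$ \emph{square-filled} if every closed walk of length four in $X^\circ$ is null-homotopic in $X$. A graph of girth at least five is square-filled.

So is every barycentric subdivision. Indeed, consider a closed walk $\sigma_1,\sigma_2,\sigma_3,\sigma_4$ of simplices, consecutive ones being comparable. If two opposite terms are comparable, the walk lies in the union of two simplices of the subdivision which share those terms. Otherwise, after a rotation, $\sigma_1$ and $\sigma_3$ are faces of both $\sigma_2$ and $\sigma_4$. The walk then lies in the closed star of the vertex $\sigma_1\cup\sigma_3$ of the subdivision.

We may therefore subdivide the complex in Theorem~\ref{thm:criterion}. Throughout Sections~\ref{sec:H}--\ref{sec:mult}, we fix a prime $p\geq5$, the group $\Lambda=(\Z/p)^2$, a finite connected square-filled complex $K$, and a surjection $\theta\colon\pi_1(K)\to\Lambda$.

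\section{The graph $H(K,\theta)$}\label{sec:H}

We first describe the two base graphs, and then the bundle over their product.

\subsection{Rings of odd cycles}
Let $R_\infty$ be the following infinite graph. Take a two-way infinite path with vertices $y_j$ $(j\in\Z)$. For each $i\in\Z$, add a path with $p-3$ edges from $y_{2i+3}$ to $y_{2i}$ through new vertices, called an \emph{ear}. This ear and the path $y_{2i}y_{2i+1}y_{2i+2}y_{2i+3}$ form a $p$-cycle $D_i$, called a \emph{cell}. Consecutive cells share one edge, and other pairs of cells are disjoint. Let $\tau$ be the automorphism with $\tau(y_j)=y_{j+2}$, so that $\tau(D_i)=D_{i+1}$.

Define a homomorphism $c\colon R_\infty\to C_p$ by putting $c(y_j)=j$ and giving the inner vertices of the ear of $D_i$ the values $2i+4,\dots,2i+p-1$ in order. It maps each cell isomorphically onto $C_p$, and
\begin{equation}\label{eqn:shift}
c\circ\tau=c+2.
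\end{equation}

For $n>p$, let $R_n$ be the quotient of $R_\infty$ by $\tau^n$. The images of cells are again called cells. A closed walk in $R_n$ lifts to a walk from some vertex $x$ to $\tau^{nk}(x)$, and we call $k$ its \emph{winding number}. Put
\[
B_1=R_{p+1},\qquad B_2=R_{p+2},
\]
and let $\omega_i$ be a $\Z/p$-valued voltage on $B_i$ whose value on each closed walk is the winding number modulo $p$. Cells have voltage zero.

\begin{lemma}\label{lem:ring}
The graphs $B_1$ and $B_2$ have the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The cycles of length at most $p$ in $B_i$ are exactly the cells. In particular, $B_i$ has girth $p$ and is square-free. It is connected, and each of its vertices lies in a cell.
\item $B_i\to C_{p-2}$.
\item Let $G$ be connected and $g\colon G\to B_i$ a homomorphism. If $\omega_i(g\gamma)=0$ for every closed walk $\gamma$ at some fixed vertex of $G$, then $G\to C_p$.
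\item There is no homomorphism $B_1\to B_2$, and none $B_2\to B_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Place $y_j$ at the point $j$ of the real line, and space the vertices of each ear evenly between its ends. Adjacent vertices are then at distance at most $3/2$, while $\tau^n$ translates by $2n$. So a closed walk in $R_n$ with nonzero winding number has length at least $4n/3>p$. Thus a cycle of length at most $p$ lifts to a cycle of $R_\infty$. As $R_\infty$ is a row of polygons glued along edges, each of its cycles bounds a union of $k\geq1$ consecutive cells and has length $k(p-2)+2$. This is at most $p$ only for $k=1$. The last assertion is clear.

(2) Send $y_j$ to $0$ for even $j$ and to $1$ for odd $j$. Send each ear to the walk $1,2,\dots,p-3,0$ in $C_{p-2}$.

(3) Write $B_i=R_n$, and choose a lift to $R_\infty$ of the image of the fixed vertex. For $v\in V(G)$, take a walk from the fixed vertex to $v$, lift its image, and apply $c$ to the endpoint. Another choice of walk changes the endpoint by $\tau^{nk}$ with $p\mid k$, which does not affect $c$ by \eqref{eqn:shift}. This defines a homomorphism $G\to C_p$.

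(4) Suppose $f\colon R_n\to R_m$ is a homomorphism, where $\{n,m\}=\{p+1,p+2\}$. By (1), it maps each cell isomorphically onto a cell. The group $\pi_1(R_\infty)$ is generated by conjugates of cells, and cells have winding number zero. Hence $f$ lifts to a homomorphism $\tilde f\colon R_\infty\to R_\infty$, and
\begin{equation}\label{eqn:period}
\tilde f\circ\tau^n=\tau^{mk}\circ\tilde f
\end{equation}
for some $k\in\Z$. Consecutive cells share an edge, so their images are equal or consecutive. It follows that $|mk|\leq n<2m$, and so $k\in\{-1,0,1\}$.

Both $c\tilde f$ and $c$ map each cell isomorphically onto $C_p$. On $D_0$ we therefore have $c\tilde f=\pm c+d$ for some sign and some $d\in\Z/p$. An isomorphism between two cycles is determined by its values at the ends of one edge, so this identity passes from each cell to its neighbors and holds on all of $R_\infty$. Applying $c$ to \eqref{eqn:period} and using \eqref{eqn:shift}, we get $\pm n\equiv mk\pmod p$. But $n$ and $m$ are congruent to $1$ and $2$ in some order, $|k|\leq1$, and $p\geq5$. This is a contradiction.
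\end{proof}

\subsection{The definition of $H(K,\theta)$}
Let $B=B_1\times B_2$, with the $\Lambda$-valued voltage $\omega=(\omega_1,\omega_2)$. Let $W$ be the derived graph of $K^\circ$ with respect to $\theta$. It is reflexive, and it is connected because $\theta$ is surjective. The group $\Lambda$ acts on $W$ by the automorphisms $\lambda\cdot(x,s)=(x,s+\lambda)$.

\begin{definition}\label{def:H}
The graph $H=H(K,\theta)$ has vertex set $V(B)\times V(W)\times V(W)$. Two vertices $(b,w_0,w_1)$ and $(b',w_0',w_1')$ are adjacent if and only if
\[
b\sim b',\qquad w_0\sim\omega(b,b')\cdot w_1',\qquad w_1\sim\omega(b,b')\cdot w_0'.
\]
\end{definition}

This relation is symmetric because $\omega(b',b)=-\omega(b,b')$. The first coordinate is a homomorphism $H\to B$, so $H$ has no loops. The crossing of the indices $0$ and $1$ in the definition has the effect that lifting a homomorphism $G\to B$ to $H$ is a problem about the bipartite graph $G\times K_2$ alone.

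\begin{proposition}\label{prop:lift}
A homomorphism $g\colon G\to B$ lifts to a homomorphism $G\to H$ if and only if there is a homomorphism $z\colon G\times K_2\to K^\circ$ such that
\begin{equation}\label{eqn:lift}
\theta(z\gamma)=\omega(g\,\pr\,\gamma)\qquad\text{for every closed walk $\gamma$ in $G\times K_2$.}
\end{equation}
\end{proposition}
\begin{proof}
Any map $V(G)\to V(H)$ lying over $g$ can be written as
\[
v\longmapsto\bigl(g(v),\ (z(v,0),t(v,0)),\ (z(v,1),t(v,1))\bigr)
\]
for functions $z$ and $t$ from $V(G\times K_2)$ to $V(K)$ and $\Lambda$. By Definition~\ref{def:H}, it is a homomorphism exactly when $z$ is a homomorphism to $K^\circ$ and
\[
\theta\bigl(z(q),z(q')\bigr)=\omega\bigl(g\,\pr(q),g\,\pr(q')\bigr)+t(q')-t(q)
\]
for all adjacent vertices $q,q'$ of $G\times K_2$. By \eqref{eqn:coboundary}, such a function $t$ exists if and only if \eqref{eqn:lift} holds.
\end{proof}

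\begin{proposition}\label{prop:basic}
The graph $H$ is connected, and $C_p\to H\to C_{p-2}$.
\end{proposition}
\begin{proof}
We have $H\to B_1\to C_{p-2}$. Mapping $C_p$ onto a cell in each of $B_1$ and $B_2$ gives a homomorphism $C_p\to B$ under which all closed walks have voltage zero. It lifts to $H$ by Proposition~\ref{prop:lift}, with $z$ constant.

Let $(b,w_0,w_1)$ be a vertex of $H$, and let $b'\sim b$. The vertex
\[
\bigl(b',\ \omega(b',b)\cdot w_1,\ \omega(b',b)\cdot w_0\bigr)
\]
is adjacent to every vertex $(b,\hat w_0,\hat w_1)$ with $\hat w_0\sim w_0$ and $\hat w_1\sim w_1$. As $W$ is connected and reflexive, all vertices over $b$ lie in one component of $H$, and this component contains a vertex over $b'$. Since $B$ is connected, so is $H$.
\end{proof}

\section{Tori in $K$ obstruct multiplicativity}\label{sec:non}

This section establishes one direction of Theorem~\ref{thm:criterion}.

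\begin{theorem}\label{thm:non}
If $\theta$ maps some abelian subgroup of $\pi_1(K)$ onto $\Lambda$, then $H$ is not multiplicative.
\end{theorem}

\subsection{The graphs $G_1$ and $G_2$}\label{subsec:Gi}
Let $L\geq5$, and let $P=C_L^\circ$ be the reflexive cycle with vertices $0,\dots,L-1$. Let $\kappa$ be the $\Z/p$-valued voltage on $P$ with $\kappa(L-1,0)=1$ and $\kappa(0,L-1)=-1$, and with value zero elsewhere. For $i\in\{1,2\}$, let $G_i$ be the derived graph of $B_i\times P$ for the voltage $\omega_i-\kappa$. Its vertices are triples $(b,j,s)$, and $(b,j,s)\sim(b',j',s')$ if and only if
\begin{equation}\label{eqn:Gi}
b\sim b',\qquad j\sim j',\qquad s'=s+\omega_i(b,b')-\kappa(j,j').
\end{equation}
The graph $G_i$ is connected. For each $j$, the vertices with second coordinate $j$ span a copy of the derived graph $\widehat B_i=B_i^{\omega_i}$. Since cells have voltage zero, every vertex of $\widehat B_i$ lies in a $p$-cycle.

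\begin{lemma}\label{lem:notcolorable}
For every $L\geq5$, neither $G_1$ nor $G_2$ maps to $H$.
\end{lemma}
\begin{proof}
Since $H$ maps to both $B_1$ and $B_2$, it is enough to show that $G_1\not\to B_2$ and $G_2\not\to B_1$. The two proofs are the same, so we give the first.

Suppose that homomorphisms $e,e'\colon\widehat B_1\to B_2$ satisfy $e(x)\sim e'(y)$ whenever $x\sim y$. We claim that $e=e'$. Each vertex $y$ lies in a $p$-cycle, on which $e$ is injective because $B_2$ has girth $p$. So $y$ has neighbors $x_1,x_2$ with $e(x_1)\neq e(x_2)$. Both $e(y)$ and $e'(y)$ are adjacent to $e(x_1)$ and $e(x_2)$. As $B_2$ is square-free, $e(y)=e'(y)$.

Now let $f\colon G_1\to B_2$ be a homomorphism, and put $f_j(b,s)=f(b,j,s)$. By \eqref{eqn:Gi}, the claim applies to $f_j$ and $f_{j+1}$ for $0\leq j<L-1$. It also applies to $f_{L-1}$ and the homomorphism $(b,s)\mapsto f_0(b,s-1)$. Hence $f_0(b,s)=f_0(b,s-1)$ for all $b$ and $s$. So $f_0$ does not depend on $s$, and it induces a homomorphism $B_1\to B_2$. This contradicts Lemma~\ref{lem:ring}(4).
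\end{proof}

\begin{lemma}\label{lem:productmaps}
Let $T$ be a reflexive subgraph of $P\times P$, and let $h\colon T\to K^\circ$ be a homomorphism such that
\begin{equation}\label{eqn:h}
\theta(h\gamma)=\bigl(\kappa(\gamma_1),\kappa(\gamma_2)\bigr)\qquad\text{for every closed walk $\gamma=(\gamma_1,\gamma_2)$ in $T$.}
\end{equation}
If $F$ is a subgraph of $G_1\times G_2$ whose projection to $P\times P$ is contained in $T$, then $F\to H$.
\end{lemma}
\begin{proof}
Let $g\colon F\to B_1\times B_2$ and $r\colon F\to T$ be the projections. By \eqref{eqn:Gi}, for any closed walk in $G_i$, the $\omega_i$-voltage of its projection to $B_i$ equals the $\kappa$-voltage of its projection to $P$. Hence $\omega(g\gamma)=\theta(hr\gamma)$ for every closed walk $\gamma$ in $F$. Apply Proposition~\ref{prop:lift} with $z=h\circ r\circ\pr$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:non}}
By assumption there are commuting elements $a,a'\in\pi_1(K)$ with $\theta(a)=(1,0)$ and $\theta(a')=(0,1)$. So there is a continuous map $h_0\colon(\mathbb R/\Z)^2\to K$ which sends the two coordinate circles to loops representing $a$ and $a'$.

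Identify the vertices of $P\times P$ with the points $(j/L,j'/L)$ of the torus. For large $L$, the Lebesgue number lemma provides, for each such point $q$, a vertex $h(q)$ of $K$ whose open star contains the image under $h_0$ of the closed square with center $q$ and side $2/L$. If $q\sim q'$ in $P\times P$, then $h_0$ maps the segment from $q$ to $q'$ into the open stars of both $h(q)$ and $h(q')$. Thus $h\colon P\times P\to K^\circ$ is a homomorphism. Moreover, for each closed walk $\gamma$ in $P\times P$, linear interpolation within simplices is a free homotopy between $h_0\gamma$ and $h\gamma$. This gives \eqref{eqn:h} with $T=P\times P$.

Now $G_1\times G_2\to H$ by Lemma~\ref{lem:productmaps}, while neither factor maps to $H$ by Lemma~\ref{lem:notcolorable}. \qed

\section{Multiplicativity of $H(K,\theta)$}\label{sec:mult}

We next prove the converse of Theorem~\ref{thm:non}.

\begin{theorem}\label{thm:mult}
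If $\theta$ maps no abelian subgroup of $\pi_1(K)$ onto $\Lambda$, then $H$ is multiplicative.
\end{theorem}

\subsection{Results from the literature}
Two earlier theorems on graphs are needed.

\begin{theorem}[\cite{HHMN88}]\label{thm:cycles}
Every odd cycle is multiplicative.
\end{theorem}

\begin{theorem}[\cite{FKN}; see also \cite{Mat25}]\label{thm:FKN}
Let $F$ and $S$ be finite connected graphs with at least two vertices, where $S$ is square-free. Let $f\colon F\to S$ be a homomorphism and $u\in V(F)$. If the centralizer of $f_*\pi_1(F,u)$ in $\pi_1(S,f(u))$ is trivial, then the component of $\Hom(F,S)$ containing $f$ is contractible.
\end{theorem}

To obtain this formulation from \cite{FKN}, note that the component has a contractible universal cover by Theorems~4.1 and~5.1 there. By Propositions~6.4 and~6.5 there, its fundamental group injects into the set of walks that are topologically valid for $f,f,u$. By definition, this set is the centralizer above.

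We also use standard facts about free groups \cite{LS01}. Their subgroups are free, the centralizer of a nontrivial element is cyclic, and a free group with a cyclic subgroup of finite index is cyclic. The trivial group counts as cyclic.

\subsection{Homomorphisms from a product}\label{subsec:products}
Let $G$ and $G'$ be connected non-bipartite graphs. Fix an edge $u_0u_1$ of $G$ and an edge $u'_0u'_1$ of $G'$. Define homomorphisms
\begin{align*}
\iota&\colon G\times K_2\to G\times G'\times K_2,&\iota(v,i)&=(v,u'_i,i),\\
\iota'&\colon G'\times K_2\to G\times G'\times K_2,&\iota'(v',i)&=(u_i,v',i).
\end{align*}
These three graphs are connected, and we take $(u_0,0)$, $(u'_0,0)$ and $(u_0,u'_0,0)$ as their base points. Closed walks at $(u_0,0)$ in $G\times K_2$ correspond to closed walks of even length at $u_0$ in $G$, and similarly for the other two graphs.

\begin{lemma}\label{lem:grid}
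Let $X$ be a square-filled complex and $z\colon G\times G'\times K_2\to X^\circ$ a homomorphism. Let $A$ and $A'$ be the images in $\pi_1(X)$ of the homomorphisms induced by $z\iota$ and $z\iota'$. Then every element of $A$ commutes with every element of $A'$, and $AA'$ is the image of the homomorphism induced by $z$.
\end{lemma}
\begin{proof}
Let $\alpha=(\alpha_0,\dots,\alpha_m)$ and $\beta=(\beta_0,\dots,\beta_n)$ be closed walks of even length at $u_0$ and $u'_0$. Let $a\in A$ and $a'\in A'$ be the elements that they determine. Attach the walk $u_0,u_1,u_0$ to both ends of $\alpha$, and the walk $u'_0,u'_1,u'_0$ to both ends of $\beta$. This does not change $a$ or $a'$. If $m=n$, it does not change the class of the walk $(\alpha,\beta)$ either. So we may assume that $\alpha_1=\alpha_{m-1}=u_1$ and $\beta_1=\beta_{n-1}=u'_1$.

Consider the plane graph whose vertices are the integer points $(i,j)\in[0,m]\times[0,n]$ with $i\equiv j\pmod2$, two of them being adjacent when they differ by $(\pm1,\pm1)$. It is connected, and all its bounded faces are $4$-cycles. The map
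\[
(i,j)\longmapsto z(\alpha_i,\beta_j,\,i\bmod2)
\]
is a homomorphism from it to $X^\circ$. Since $X$ is square-filled, any two walks in the plane graph with the same ends have homotopic images.

The zigzag walks along the bottom and the top of the rectangle both represent $a$. Those along the left and right sides both represent $a'$. Hence $aa'=a'a$. When $m=n$, the diagonal shows that the image of $(\alpha,\beta)$ represents $aa'$. Every closed walk at the base point of $G\times G'\times K_2$ comes from such a pair $(\alpha,\beta)$, which proves the last assertion.
\end{proof}

\begin{proposition}[Cf.~\cite{Wro17,TW19}]\label{prop:trichotomy}
Let $S$ be a connected graph of girth $p$, and let $\varphi\colon G\times G'\to S$ be a homomorphism. Define $f\colon G\times K_2\to S$ and $f'\colon G'\times K_2\to S$ by
\[
f(v,i)=\varphi(v,u'_i),\qquad f'(v',i)=\varphi(u_i,v').
\]
Then at least one of the following holds.
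\begin{itemize}
\item[\textup{(C)}] $G\times G'\to C_p$.
\item[\textup{(L)}] The map $f'$ is trivial on $\pi_1$, and there is a homomorphism $g\colon G\to S$ such that $g\circ\pr$ and $f$ lie in the same component of $\Hom(G\times K_2,S)$.
\item[\textup{(R)}] The map $f$ is trivial on $\pi_1$, and there is a homomorphism $g'\colon G'\to S$ such that $g'\circ\pr$ and $f'$ lie in the same component of $\Hom(G'\times K_2,S)$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $A$, $A'$ and $\Pi$ be the subgroups of the free group $\pi_1(S)$ obtained as the images of $f_*$, $f'_*$ and $\varphi_*$. Apply Lemma~\ref{lem:grid} to $\varphi\circ\pr$. It shows that $A$ and $A'$ commute, and that $AA'$ has index at most two in $\Pi$.

Suppose first that $A$ and $A'$ are both cyclic. Then $AA'$ is abelian, hence cyclic, and so $\Pi$ is cyclic. The homomorphism $\varphi$ lifts to the connected covering graph of $S$ with fundamental group $\Pi$. This graph has at most one cycle. It is not bipartite, because $G\times G'$ is not. So it consists of an odd cycle $C_\ell$ with trees attached, and it maps to $C_\ell$. The cycle projects to an odd closed walk in $S$, whence $\ell\geq p$. Thus (C) holds.

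Suppose next that $A$ is not cyclic. Then its centralizer in $\pi_1(S)$ is trivial, and in particular $A'$ is trivial. By Theorem~\ref{thm:FKN}, the component $Y$ of $\Hom(G\times K_2,S)$ containing $f$ is contractible.

Exchanging the two vertices of $K_2$ induces an automorphism $\nu$ of the poset $\Hom(G\times K_2,S)$. We show that $\nu(Y)=Y$. For adjacent vertices $x,y$ of $G'$, define a homomorphism $f_{x,y}\colon G\times K_2\to S$ by
\[
f_{x,y}(v,0)=\varphi(v,x),\qquad f_{x,y}(v,1)=\varphi(v,y).
\]
If $x$ and $\hat x$ are both adjacent to $y$, then the pointwise union of $f_{x,y}$ and $f_{\hat x,y}$ is an element of $\Hom(G\times K_2,S)$. So these two homomorphisms lie in the same component, and the same is true when the second index is changed. Now choose a walk $x_0,x_1,\dots,x_{2k+1}$ in $G'$ which starts with $u'_0,u'_1$ and ends with $u'_1,u'_0$. It exists because $G'$ has an odd closed walk at $u'_1$. The sequence
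\[
f=f_{x_0,x_1},\ f_{x_2,x_1},\ f_{x_2,x_3},\ \dots,\ f_{x_{2k},x_{2k+1}}=\nu(f)
\]
lies in $Y$. Hence $\nu(Y)=Y$.

By the Lefschetz fixed point theorem \cite[Section~2.C]{Hat02}, $\nu$ fixes a point of the order complex of $Y$. The chain which carries this point is mapped to itself by $\nu$, and so it is fixed elementwise. Thus there is $\eta\in Y$ with $\eta(v,0)=\eta(v,1)$ for all $v\in V(G)$. Choose $g(v)\in\eta(v,0)$ for each $v$. If $u\sim v$, then $(u,0)\sim(v,1)$, and so $g(u)\sim g(v)$. Hence $g$ is a homomorphism, and $g\circ\pr\leq\eta$ lies in $Y$. This proves (L).

If $A'$ is not cyclic, the symmetric argument gives (R).
\end{proof}

\subsection{The proof of Theorem~\ref{thm:mult}}
Suppose that $G\times G'\to H$, but that neither $G$ nor $G'$ maps to $H$. Passing to components, we may assume that $G$ and $G'$ are connected. They are not bipartite, since $H$ has an edge. Neither of them maps to $C_p$, by Proposition~\ref{prop:basic}. We use the notation of Subsection~\ref{subsec:products}.

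Projecting the given homomorphism to $B$, we obtain homomorphisms $\varphi_i\colon G\times G'\to B_i$ for $i\in\{1,2\}$. Let $f_i$ and $f'_i$ be the associated maps from Proposition~\ref{prop:trichotomy}. By Proposition~\ref{prop:lift}, there is a homomorphism $z\colon G\times G'\times K_2\to K^\circ$ such that
\begin{equation}\label{eqn:two}
\theta(z\iota\gamma)=\bigl(\omega_1(f_1\gamma),\omega_2(f_2\gamma)\bigr),\qquad
\theta(z\iota'\gamma')=\bigl(\omega_1(f'_1\gamma'),\omega_2(f'_2\gamma')\bigr)
\end{equation}
for all closed walks $\gamma$ in $G\times K_2$ and $\gamma'$ in $G'\times K_2$.

Apply Proposition~\ref{prop:trichotomy} to $\varphi_1$ and to $\varphi_2$. Alternative (C) is excluded by Theorem~\ref{thm:cycles}. After exchanging $G$ and $G'$ if necessary, we may assume that $\varphi_1$ satisfies (L), with a homomorphism $g_1\colon G\to B_1$. Two cases remain.

\smallskip
\emph{Case 1: $\varphi_2$ satisfies \textup{(L)}}, with a homomorphism $g_2\colon G\to B_2$. By Lemma~\ref{lem:invariance}, we have $\omega_i(f_i\gamma)=\omega_i(g_i\,\pr\,\gamma)$ for $i\in\{1,2\}$ and every closed walk $\gamma$ in $G\times K_2$. So \eqref{eqn:two} says that $(g_1,g_2)\colon G\to B$ and $z\iota\colon G\times K_2\to K^\circ$ satisfy \eqref{eqn:lift}. Proposition~\ref{prop:lift} gives $G\to H$, a contradiction.

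\smallskip
\emph{Case 2: $\varphi_2$ satisfies \textup{(R)}}, with a homomorphism $g'_2\colon G'\to B_2$. Since $G\not\to C_p$, Lemma~\ref{lem:ring}(3) gives a closed walk at $u_0$ whose image under $g_1$ has nonzero voltage. Traversing it twice, we obtain a closed walk $\gamma$ at the base point of $G\times K_2$. As $p$ is odd, Lemma~\ref{lem:invariance} yields
\[
\omega_1(f_1\gamma)=\omega_1(g_1\,\pr\,\gamma)\neq0.
\]
On the other hand $\omega_2(f_2\gamma)=0$, because $f_2$ is trivial on $\pi_1$ by (R). So by \eqref{eqn:two}, the class $a\in\pi_1(K)$ of $z\iota\gamma$ satisfies $\theta(a)=(s,0)$ with $s\neq0$.

In the same way, using $g'_2$ and the triviality of $f'_1$ on $\pi_1$, we find a closed walk $\gamma'$ at the base point of $G'\times K_2$ such that the class $a'$ of $z\iota'\gamma'$ satisfies $\theta(a')=(0,s')$ with $s'\neq0$. Since $K$ is square-filled, $a$ and $a'$ commute by Lemma~\ref{lem:grid}. They generate an abelian subgroup which $\theta$ maps onto $\Lambda$, again a contradiction. \qed

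\section{Undecidability}\label{sec:undec}

It remains to find complexes for which condition (2) of Theorem~\ref{thm:criterion} cannot be decided. We use the Novikov--Boone theorem in the following form \cite[Chapter~12]{Rot95}: there is a finitely presented group $\Gamma$ such that the halting problem is many-one reducible to the problem of deciding whether a word in the generators of $\Gamma$ represents the identity.

Given such a word $w$, add three generators and one relation to the presentation of $\Gamma$ to define
\[
\Gamma_w=\bigl\langle\,\Gamma,t,a,b\bigm|[a,b]=[w,t]\,\bigr\rangle.
\]
Define a surjection $\theta_w\colon\Gamma_w\to(\Z/p)^2$ by $\theta_w(a)=(1,0)$ and $\theta_w(b)=(0,1)$, and by sending $t$ and the generators of $\Gamma$ to zero.

\begin{lemma}\label{lem:group}
Some abelian subgroup of $\Gamma_w$ is mapped onto $(\Z/p)^2$ by $\theta_w$ if and only if $w=1$ in $\Gamma$.
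\end{lemma}
\begin{proof}
If $w=1$, then $a$ and $b$ generate such a subgroup.

Suppose $w\neq1$. Then $[w,t]$ has infinite order in the free product $\Gamma*\langle t\rangle$. Hence $\Gamma_w$ is the free product of $\Gamma*\langle t\rangle$ and the free group $F(a,b)$, amalgamated along an infinite cyclic subgroup. It acts without inversions on the Bass--Serre tree \cite[Chapter~I]{Ser80}. The vertex stabilizers are the conjugates of the two factors. The edge stabilizers are the conjugates of $\langle[a,b]\rangle$, so they lie in the kernel of $\theta_w$.

Let $x,y\in\Gamma_w$ commute, and put $M=\langle x,y\rangle$. It suffices to show that $\theta_w(M)$ is cyclic. If each of $x$ and $y$ fixes a vertex, then they fix a common vertex, since they commute. In this case $M$ is conjugate into $\Gamma*\langle t\rangle$, on which $\theta_w$ vanishes, or into $F(a,b)$, whose abelian subgroups are cyclic.

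Otherwise one of $x$ and $y$ acts as a nontrivial translation along an axis. Since $M$ commutes with this element, it preserves the axis and acts on it by translations. The kernel of the resulting homomorphism $M\to\Z$ fixes an edge, and so lies in the kernel of $\theta_w$. Therefore $\theta_w(M)$ is a quotient of a subgroup of $\Z$.
\end{proof}

We can now assemble the results announced in Section~\ref{sec:intro}.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Replace $K$ by its barycentric subdivision, as in Subsection~\ref{subsec:simplification}, and take the graph of Definition~\ref{def:H}. This construction is effective. The assertions are Proposition~\ref{prop:basic} and Theorems~\ref{thm:non} and~\ref{thm:mult}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $w$, compute a triangulation $K_w$ of the presentation complex of $\Gamma_w$, and then the graph $H(K_w,\theta_w)$. This graph is connected and lies between $C_p$ and $C_{p-2}$. By Theorem~\ref{thm:criterion} and Lemma~\ref{lem:group}, it is multiplicative if and only if $w\neq1$ in $\Gamma$. So the complement of the halting problem is many-one reducible to multiplicativity for graphs of the stated kind.

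On the other hand, the non-multiplicative graphs can be enumerated by searching through all triples of finite graphs. Hence the set of multiplicative graphs belongs to $\Pi^0_1$, and it is $\Pi^0_1$-complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Take $p=L=5$. Let $K$ be the $1$-dimensional complex consisting of two $5$-cycles with one common vertex. It is square-filled. Let $\theta$ send its two cycles to $(1,0)$ and $(0,1)$. The abelian subgroups of the free group $\pi_1(K)$ are cyclic, so the connected graph $H(K,\theta)$ is multiplicative by Theorem~\ref{thm:mult}.

Consider the connected graphs $G_1$ and $G_2$ of Subsection~\ref{subsec:Gi}. Choose $5$-cycles $C\subseteq G_1$ and $C'\subseteq G_2$ among the vertices with second coordinate $0$. The projection of $(G_1\times C')\cup(C\times G_2)$ to $P\times P$ is contained in
\[
T=(P\times\{0\})\cup(\{0\}\times P).
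\]
The evident isomorphism $h\colon T\to K^\circ$ satisfies \eqref{eqn:h}. So $(G_1\times C')\cup(C\times G_2)$ maps to $H(K,\theta)$ by Lemma~\ref{lem:productmaps}. By Lemma~\ref{lem:notcolorable}, neither $G_1$ nor $G_2$ does.
\end{proof}

\begin{corollary}\label{cor:consequences}
The following statements hold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item There is no computable function $N$ such that, for every non-multiplicative graph $H$, the failure of multiplicativity is witnessed by graphs $G$ and $G'$, at least one of which has at most $N(|V(H)|)$ vertices.
\item If ZFC is consistent, then there is a multiplicative graph whose multiplicativity cannot be proved in ZFC.
\item For every $k\geq3$, multiplicativity is undecidable for graphs of chromatic number $k$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Recall that the exponential graph $H^G$ is a finite graph, possibly with loops, such that $G\times G'\to H$ if and only if $G'\to H^G$. It has no loops when $G\not\to H$. Thus a given $G$ is part of a witness if and only if $G\not\to H$ and $H^G\not\to H$, which can be tested. A computable bound on one factor would therefore make multiplicativity decidable.

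(2) For each non-multiplicative graph, ZFC proves that it is not multiplicative, by checking a witness. So if ZFC is consistent, it proves multiplicativity only for multiplicative graphs. If it did so for all of them, both the multiplicative and the non-multiplicative graphs could be enumerated, contrary to Theorem~\ref{thm:main}.

(3) Take $p=5$, and fix a graph $S$ of chromatic number $k$ and girth greater than five; such a graph exists by \cite{Erd59}. It is multiplicative by \cite{Wro17}. Consider the disjoint union of $S$ and $H(K_w,\theta_w)$, which has chromatic number $k$. If $w\neq1$, this union is multiplicative, because a product of connected non-bipartite graphs is connected and so maps into one of the two parts. If $w=1$, the connected graphs $G_1$ and $G_2$ from the proof of Theorem~\ref{thm:non} contain $5$-cycles, so they do not map to $S$. They then witness that the union is not multiplicative.
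\end{proof}

\end{document}
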